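\documentclass[letterpaper,fleqn]{article}
\usepackage[margin=1.4in]{geometry}
\usepackage{mathptmx}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem*{remain}{Theorem \ref{th:main}}
\newtheorem*{recor}{Corollary \ref{cor:main}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\free}{\mathbb{F}}
\newcommand{\os}{\mathcal{X}}
\newcommand{\fc}{\mathcal{F}}
\newcommand{\cs}{\mathcal{CS}}
\newcommand{\rose}{\mathcal{R}}
\newcommand{\dsym}{d^{\mathrm{sym}}_{\os}}
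\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Cdim}{Confdim}

\begin{document}

\title{\textbf{\Large Hyperbolic extensions of free groups\\ with no low-dimensional model}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that hyperbolic free-by-free groups admit no hyperbolization theorem in bounded dimension. For each $r\ge 3$ we construct convex cocompact free subgroups of $\Out(F_r)$ whose extension groups are hyperbolic and two-dimensional, but have no proper semisimple action on a complete CAT(0) space of dimension less than $r-1$. With $r$ fixed, the conformal dimension of these groups and the least dimension of a faithful complex representation can be made arbitrarily large. The construction rests on a density theorem in Outer space: any $k$ outer automorphisms lie within Lipschitz distance $O(\log\log k)$ of a free basis for a purely atoroidal, convex cocompact subgroup.
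\end{abstract}

\section{Introduction}

Let $\free$ be a free group of rank $r\ge 3$. The preimage in $\Aut(\free)$ of a subgroup $\Gamma\le\Out(\free)$ is an extension
\[1\longrightarrow \free\longrightarrow E_\Gamma\longrightarrow\Gamma\longrightarrow 1.\]
Many subgroups $\Gamma$ are now known for which $E_\Gamma$ is Gromov hyperbolic. This paper asks whether that coarse negative curvature can always be realized by a geometry of controlled dimension, and shows that it cannot.

The model for such a realization is the hyperbolization of fibered $3$--manifolds.

\begin{theorem}[Thurston \cite{Thu}]\label{th:thurston}
If $\phi$ is a pseudo-Anosov mapping class of a closed orientable surface $S$ of genus at least $2$, then $\pi_1(S)\rtimes_\phi\Z$ is a cocompact lattice in $\mathrm{PSL}_2(\C)$.
\end{theorem}

Three quantities are bounded here, independently of $S$ and $\phi$: the dimension of a negatively curved space on which the group acts geometrically, the conformal dimension of its boundary, and the dimension of a faithful linear representation.

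For free groups, hyperbolic extensions are supplied by work of Dowdall and Taylor. Call a finitely generated $\Gamma\le\Out(\free)$ \define{convex cocompact} if its orbit maps to the free factor complex $\fc$ are quasi-isometric embeddings. By \cite{DT2}, this holds exactly when an orbit of $\Gamma$ in Outer space is undistorted and its points are joined by uniformly strongly contracting geodesics. Call $\Gamma$ \define{purely atoroidal} if no infinite order element of $\Gamma$ fixes a nontrivial conjugacy class of $\free$.

\begin{theorem}[{Dowdall--Taylor \cite[Theorem 1.1]{DT1}}]\label{th:DT}
If $\Gamma\le\Out(\free)$ is purely atoroidal and convex cocompact, then $E_\Gamma$ is hyperbolic.
\end{theorem}

When $\Gamma$ is free of finite rank, $E_\Gamma$ is the fundamental group of a compact aspherical $2$--complex, so one might hope for a model of dimension two or not much more. Our main result says that all three bounds coming from Theorem \ref{th:thurston} fail for these groups. In the statement, $\free$ has \define{almost fixed points} if, for each $\epsilon>0$, some point is moved less than $\epsilon$ by every element of a fixed basis. The dimensions involved are defined in \S\ref{sec:background}.

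\begin{theorem}\label{th:main}
For every $r\ge3$ and $d\ge1$ there is a free, purely atoroidal, convex cocompact subgroup $\Gamma\le\Out(\free)$ whose hyperbolic extension $E_\Gamma$ has the following properties.
\begin{enumerate}
\item In every isometric action of $E_\Gamma$ on a complete CAT(0) space of dimension at most $r-2$, the fiber $\free$ has almost fixed points.
\item The conformal dimension of $\partial E_\Gamma$ is greater than $d$.
\item No representation $E_\Gamma\to\GL_d(\C)$ is faithful.
\end{enumerate}
\end{theorem}

The actions in (1) need not be proper or cocompact, and the spaces need not be locally compact or polyhedral. The conclusion cannot be extended from $\free$ to $E_\Gamma$, since $E_\Gamma$ acts on the Cayley tree of $\Gamma$.

The \define{CAT(0) dimension} of a group is the least dimension of a complete CAT(0) space on which it acts properly by semisimple isometries, and is $\infty$ if there is no such space. Geometric actions are proper and semisimple.

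\begin{corollary}\label{cor:main}
Let $E_\Gamma$ be as in Theorem \ref{th:main}.
\begin{enumerate}
\item $E_\Gamma$ has geometric dimension $2$ and CAT(0) dimension at least $r-1$.
\item If $E_\Gamma$ acts by cellular isometries on a piecewise Euclidean or piecewise hyperbolic CAT(0) complex with finitely many shapes of cells and dimension at most $r-2$, then $\free$ fixes a point.
\end{enumerate}
Moreover, for each fixed $r\ge3$ the hyperbolic groups $F_r\rtimes F_k$ fall into infinitely many quasi-isometry classes, and hyperbolic groups of the form $F_n\rtimes F_2$ have arbitrarily large CAT(0) dimension.
\end{corollary}

\begin{remark}[Earlier work]
Hagen and Wise \cite{HW} proved that hyperbolic free-by-cyclic groups act geometrically on CAT(0) cube complexes. Brady and Crisp \cite{BC} found two-dimensional hyperbolic groups, one of them free-by-cyclic, with no proper action on a proper $2$--dimensional CAT(0) space. To our knowledge, no gap larger than one was known for a hyperbolic free-by-free group. Outside this class more is known: OpenAI \cite{OAI} recently used random presentations to build a two-dimensional hyperbolic group with no geometric CAT(0) action, and Tholozan and Tsouvalas \cite{TT} built residually finite nonlinear hyperbolic groups from quaternionic lattices. We use neither construction.
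\end{remark}

Convex cocompact subgroups are often produced from high powers of a few elements, which makes their orbits sparse. Theorem \ref{th:main} needs the opposite. Let $\rose$ be the standard rose in Outer space $\os$, and let $\dsym$ be the symmetrized Lipschitz metric.

\begin{theorem}\label{th:dense}
There is a constant $C$, depending only on $r\ge 3$, with the following property. For any $s_1,\dots,s_k\in\Out(\free)$ there are $x_1,\dots,x_k\in\Out(\free)$ that freely generate a purely atoroidal, convex cocompact subgroup and satisfy
\[\dsym(s_i\cdot\rose,\;x_i\cdot\rose)\le 4\log(1+\log k)+C\qquad(1\le i\le k).\]
\end{theorem}

\begin{remark}[Comparison with Teichm\"uller space]
The double logarithm reflects the doubly exponential growth of $\Out(\free)\cdot\rose$, a phenomenon exploited by Kapovich and Pfaff \cite{KP} to count conjugacy classes. It follows from Theorem \ref{th:dense} that, in a fixed rank, contracting orbits in $\os$ have arbitrarily large exponential growth rate (Remark \ref{rem:exponent}). In the Teichm\"uller space of genus $g$, the growth rate of any orbit is at most $6g-6$ \cite{ABEM}.
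\end{remark}

\begin{remark}[What is not proved]
Our results are lower bounds. We do not decide whether these groups are CAT(0), or linear, in some larger dimension. Parts (1) and (3) of Theorem \ref{th:main} are not asserted for finite index subgroups of $E_\Gamma$.
\end{remark}

\paragraph{Outline of proof.}
In \S\ref{sec:twist} we multiply each $s_i$ by a fixed power of an atoroidal, fully irreducible element, placed between two random twists $a_r\mapsto a_rw$. The twists all fix a vertex of the co-surface graph, and exponentially many of them have Lipschitz constant at most $L$. Taking $L$ of order $\log k$ therefore gives enough directions to play ping-pong with $k$ elements. This proves Theorem \ref{th:dense}.

In \S\ref{sec:growth} we attach to an isometric action of $\free$ the function $\Delta$ on $\Out(\free)$ that records the joint displacement of each basis. The key result, Theorem \ref{th:growth}, is that in CAT(0) spaces of dimension at most $r-2$, one of finitely many fixed moves always increases $\Delta$ by a definite factor. Thus $\Delta$ grows exponentially along some path of $m$ moves. On the other hand, Theorem \ref{th:dense} gives a group $\Gamma$ that comes within $O(\log m)$ of every such path. If the action extends to $E_\Gamma$, then $\Delta$ is $\Gamma$--invariant, so it can grow only by a factor polynomial in $m$. Hence $\Delta=0$.

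Sections \ref{sec:conformal} and \ref{sec:linear} obtain the other two bounds from the large number of short generators of $\Gamma$, and \S\ref{sec:finish} assembles the proof.

\section{Background}\label{sec:background}

\paragraph{Sizes of automorphisms.}
Fix a basis $a_1,\dots,a_r$ of $\free$, with word length $|\cdot|$. For $\Phi\in\Aut(\free)$ put $|\Phi|=\max_i|\Phi(a_i)|$. For $\phi\in\Out(\free)$, let $|\phi|$ be the minimum of $|\Phi|$ over its representatives, and set
\[\|\phi\|=\max\{|\phi|,|\phi^{-1}|\}.\]
These quantities are submultiplicative. Let $\rose\in\os$ be the rose with petals $a_1,\dots,a_r$ of equal length. The Lipschitz distance $d_\os$ is the logarithm of the least Lipschitz constant of a map respecting the markings, and $\dsym(G,H)=d_\os(G,H)+d_\os(H,G)$. Since $\Phi$ is realized by a $|\Phi|$--Lipschitz map of the rose,
\begin{equation}\label{eq:lip}
\dsym(\psi\cdot\rose,\;\psi\phi\cdot\rose)\le 2\log\|\phi\|\qquad\text{for all }\phi,\psi\in\Out(\free).
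\end{equation}
We identify $\free$ with the inner automorphism group, so that $\Phi g\Phi^{-1}=\Phi(g)$ in $\Aut(\free)$.

\paragraph{The co-surface graph.}
Write $(x|y)_z=\frac12(d(x,z)+d(y,z)-d(x,y))$ for the Gromov product. It satisfies $(x|y)_z+(z|y)_x=d(x,z)$ and is $1$--Lipschitz in the basepoint. A space is $\delta$--hyperbolic if
\begin{equation}\label{eq:hyp}
(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta\qquad\text{for all }x,y,z,w.
\end{equation}
The vertices of the \define{co-surface graph} $\cs$ are the primitive conjugacy classes of $\free$. Two of them are adjacent if both are represented by simple closed curves on some once-punctured surface with fundamental group $\free$. We use only the following facts.

\begin{theorem}[Mann--Reynolds, Mann \cite{Man}, Dowdall--Taylor \cite{DT3}]\label{th:cs}
For $r\ge3$ the graph $\cs$ is hyperbolic, and the following hold.
\begin{enumerate}
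\item Every atoroidal, fully irreducible $f\in\Out(\free)$ is a loxodromic WPD isometry of $\cs$. That is, for each vertex $o$ the orbit $n\mapsto f^no$ is a quasigeodesic, and for each $\rho>0$ there is $N_0\ge 1$ such that only finitely many elements of $\Out(\free)$ move both $o$ and $f^{N_0}o$ by at most $\rho$.
\item A finitely generated subgroup of $\Out(\free)$ quasi-isometrically embeds in $\cs$ if and only if it is purely atoroidal and convex cocompact.
\end{enumerate}
\end{theorem}

Hyperbolicity and (1) appear in \cite{Man} for the intersection graph, which is equivariantly quasi-isometric to $\cs$ \cite{DT3}; see also \cite{DT1}. Atoroidal, fully irreducible elements exist in every rank $r\ge3$.

\paragraph{CAT(0) spaces.}
Let $X$ be a complete CAT(0) space; see \cite{BH}. Its \define{dimension} is the supremum of the covering dimensions of its compact subsets. For an isometry $g$, the function $d_g(x)=d(x,gx)$ is convex and $2$--Lipschitz, and we have $d_{g^{-1}}=d_g$ and $d_{gh}\le d_g+d_h$.

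Let $x_t$ be the point a fraction $t$ of the way from $x_0$ to $x_1$. For $\mu>0$, a function $F$ is \define{$\mu$--convex} if
\[F(x_t)\le(1-t)F(x_0)+tF(x_1)-\mu\,t(1-t)\,d(x_0,x_1)^2\]
for all $x_0,x_1$ and $t\in[0,1]$. Each function $d(p,\cdot)^2$ is $1$--convex. A nonnegative, continuous, $\mu$--convex function has a unique minimizer $c$ on any nonempty closed convex set $Y$, because minimizing sequences are Cauchy. Letting $t\to0$ with $x_0=c$ gives
\begin{equation}\label{eq:strong}
F(y)\ge F(c)+\mu\, d(c,y)^2\qquad(y\in Y).
\end{equation}
Dimension enters only through Helly's theorem, whose short proof we recall.

\begin{lemma}[Helly]\label{lem:helly}
Let $C_1,\dots,C_n$ be closed convex subsets of $X$, with $n\ge\dim X+2$. If every $n-1$ of them have a common point, then all of them do.
\end{lemma}
\begin{proof}
Suppose not. Choose $x_i\in\bigcap_{j\ne i}C_j$, and let $\sigma$ be the standard simplex with $n$ vertices. Sending $t\in\sigma$ to the minimizer of $\sum t_i\,d(x_i,\cdot)^2$ defines a continuous map $\beta\colon\sigma\to X$ that takes the facet $\{t_i=0\}$ into $C_i$. Define $\psi\colon\beta(\sigma)\to\sigma$ by $\psi_i(x)=d(x,C_i)/\sum_jd(x,C_j)$. The compact set $\beta(\sigma)$ has dimension at most $n-2$, so the restriction of $\psi$ to $\psi^{-1}(\partial\sigma)$ extends to a map $\beta(\sigma)\to\partial\sigma\cong S^{n-2}$ \cite[Theorem VI.4]{HuW}. Composing with $\beta$ gives a map $\sigma\to\partial\sigma$ that sends each facet into itself. Its restriction to $\partial\sigma$ is homotopic to the identity, which is impossible.
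\end{proof}

\paragraph{Conformal dimension.}
For a nonelementary hyperbolic group $E$, the (Ahlfors regular) \define{conformal dimension} $\Cdim(\partial E)$ is the infimum of the numbers $Q$ for which $\partial E$ carries an Ahlfors $Q$--regular metric quasisymmetric to a visual metric. It is a quasi-isometry invariant of $E$, and it is finite \cite{MT}.

\section{Twisting into general position}\label{sec:twist}

Let $A=\langle a_1,\dots,a_{r-1}\rangle$. For $w\in A$, the \define{twist} $\tau_w$ is the automorphism that fixes $A$ pointwise and sends $a_r$ to $a_rw$. The map $w\mapsto\tau_w$ is a homomorphism. It embeds $A$ in $\Out(\free)$, because $A$ has trivial centralizer in $\free$. Denote the image by $\Theta$, and let $\Theta_L=\{\tau_w:|w|\le L\}$. Since $A$ has rank at least $2$,
\begin{equation}\label{eq:theta}
\#\Theta_L\ge3^L,\qquad\text{while}\qquad\|g\|\le L+1\text{ for all }g\in\Theta_L.
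\end{equation}
The group $\Theta$ fixes the vertex $o=[a_1]$ of $\cs$. In this section $\delta$ is a hyperbolicity constant for $\cs$, we write $|y|=d(o,y)$, and unmarked Gromov products are based at $o$.

We use ping-pong in the following form, which allows long generators to have long overlaps.

\begin{lemma}[Ping-pong]\label{lem:pingpong}
Let $x_1,\dots,x_k\in\Out(\free)$, and call the $2k$ symbols $x_i^{\pm1}$ letters. Suppose there are numbers $p(u)\ge0$ such that, for all distinct letters $u$ and $v$,
\[(uo|vo)\le p(u)\qquad\text{and}\qquad|uo|\ge p(u)+p(u^{-1})+2\delta+1.\]
Then $x_1,\dots,x_k$ freely generate a purely atoroidal, convex cocompact subgroup.
\end{lemma}
\begin{proof}
By Theorem \ref{th:cs}(2), it suffices to show that a reduced word $u_1\cdots u_m$ moves $o$ by at least $m$. Put $y_i=u_1\cdots u_io$ and $\ell_i=d(y_{i-1},y_i)$. Let $c_0=c_m=0$, and for $0<i<m$ let
\[c_i=(y_{i-1}|y_{i+1})_{y_i}=(u_i^{-1}o|u_{i+1}o).\]
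The hypotheses give $\ell_i\ge c_{i-1}+c_i+2\delta+1$.

We show by induction that $(y_0|y_{i+1})_{y_i}\le c_i+\delta$ for $0\le i<m$. This is clear for $i=0$. If it holds for $i-1$, then
\[(y_0|y_{i-1})_{y_i}=\ell_i-(y_0|y_i)_{y_{i-1}}>c_i+\delta.\]
Since $c_i\ge\min\{(y_{i-1}|y_0)_{y_i},(y_0|y_{i+1})_{y_i}\}-\delta$, it holds for $i$. Therefore $d(y_0,y_{i+1})\ge d(y_0,y_i)+\ell_{i+1}-2c_i-2\delta$, and summing gives $d(y_0,y_m)\ge m$.
\end{proof}

Fix an atoroidal, fully irreducible $f\in\Out(\free)$. The next lemma says that the points $gf^No$, for $g\in\Theta$, lie in essentially different directions from $o$. Inserting elements of this kind to prevent backtracking is a standard device; compare Yang's extension lemma \cite{Yang} and the Schottky sets used by Gou\"ezel \cite{Gou}. What matters here is how little these elements cost in Outer space.

\begin{lemma}[Few twists point the same way]\label{lem:few}
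There are $K,M,N_0\ge1$ such that, for every integer $N$ with $|N|\ge N_0$ and every $y\in\cs$, at most $M$ elements $g\in\Theta$ satisfy $(y|gf^No)>K$.
\end{lemma}
\begin{proof}
Since the orbit of $f$ is a quasigeodesic, there is $c>0$ with $(o|f^No)_{f^jo}\le c$ whenever $j$ lies between $0$ and $N$. Apply Theorem \ref{th:cs}(1) with $\rho=2c+4\delta$ to obtain $N_0$, and let $M$ be the size of the resulting finite set. Conjugating by $f^{-N_0}$ shows that the same bound holds for the pair $o,f^{-N_0}o$. Put $K=|f^{N_0}o|+\delta+1$.

Given $N$, let $z=f^{\pm N_0}o$, with the sign of $N$. Suppose $g,g'\in\Theta$ both satisfy the inequality in the statement, and let $h=g^{-1}g'$. As $g$ and $h$ fix $o$, inequality \eqref{eq:hyp} gives $(f^No|hf^No)>|z|$. We also have
\[(hz|hf^No)=(z|f^No)=|z|-(o|f^No)_z\ge|z|-c.\]
Two more uses of \eqref{eq:hyp} give $(z|hz)\ge|z|-c-2\delta$, and so $d(z,hz)\le2c+4\delta$. Hence there are at most $M$ possibilities for $h$.
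\end{proof}

Now fix $N\ge N_0$ so that $\ell=|f^No|\ge4K+4\delta+1$. All choices so far depend only on $r$.

\begin{proposition}[Random twists give a free basis]\label{prop:random}
Let $s_1,\dots,s_k\in\Out(\free)$, and let $L$ be the least integer with $3^L\ge8Mk^2$. Choose $g_1,h_1,\dots,g_k,h_k$ independently and uniformly from $\Theta_L$, and put
\[\theta_i=g_if^Nh_i^{-1},\qquad x_i=s_i\theta_i.\]
With probability at least $\frac12$, the elements $x_i$ freely generate a purely atoroidal, convex cocompact subgroup. For every outcome, $\|\theta_i\|\le C_0(1+\log k)^2$, where $C_0$ depends only on $r$.
\end{proposition}
\begin{proof}
The last assertion holds because $\|\theta_i\|\le(L+1)^2\|f^N\|$ by \eqref{eq:theta}. For the first, consider for each $i$ the conditions
\begin{itemize}
\item[(a)] $(s_i^{-1}y\,|\,g_if^No)\le K$ for $y=o$ and for $y=x_j^{\pm1}o$ with $j\ne i$;
\item[(b)] $(y\,|\,h_if^{-N}o)\le K$ for $y=x_io$ and for $y=x_j^{\pm1}o$ with $j\ne i$.
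\end{itemize}
In (a) the point $y$ is independent of $g_i$. In (b) it is independent of $h_i$, since $x_io=s_ig_if^No$. By Lemma \ref{lem:few}, each of these fewer than $4k^2$ inequalities fails with probability at most $M/3^L$. So with probability at least $\frac12$ they all hold. We assume this and verify the hypotheses of Lemma \ref{lem:pingpong}.

We have $d(s_io,x_io)=\ell$, and (a) says that $(y|x_io)_{s_io}\le K$. Taking $y=o$ gives
\begin{equation}\label{eq:long}
|x_io|\ge|s_io|+\ell-2K.
\end{equation}
Taking the other values of $y$ and changing the basepoint gives
\begin{equation}\label{eq:forward}
(x_io|x_j^{\pm1}o)\le|s_io|+K\qquad(j\ne i).
\end{equation}
Next let $z_i=h_if^{-N}o=x_i^{-1}s_io$. Then
\[(x_i^{-1}o|z_i)=(o|s_io)_{x_io}=\ell-(o|x_io)_{s_io}\ge\ell-K>K+\delta.\]
By (b), $(vo|z_i)\le K$ for every letter $v\ne x_i^{-1}$. Hence \eqref{eq:hyp} forces
\begin{equation}\label{eq:backward}
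(x_i^{-1}o|vo)\le K+\delta\qquad(v\ne x_i^{-1}).
\end{equation}
Set $p(x_i)=|s_io|+K+\delta$ and $p(x_i^{-1})=K+\delta$. The first hypothesis of Lemma \ref{lem:pingpong} follows from \eqref{eq:forward} and \eqref{eq:backward}. The second follows from \eqref{eq:long} and the choice of $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dense}]
Combine Proposition \ref{prop:random} with \eqref{eq:lip}.
\end{proof}

\section{The growth of displacement}\label{sec:growth}

Suppose $\free$ acts by isometries on a metric space $X$. For $\phi\in\Out(\free)$ represented by $\Phi$, define the \define{displacement}
\[\Delta(\phi)=\inf_{x\in X}\ \max_{1\le i\le r}\ d\big(x,\Phi(a_i)x\big).\]
This is unchanged if the basis $\Phi(a_1),\dots,\Phi(a_r)$ is conjugated by an isometry of $X$. In particular it is independent of $\Phi$, and
\begin{equation}\label{eq:invariant}
\Delta(\gamma\phi)=\Delta(\phi)\quad\text{for all }\gamma\in\Gamma,\text{ provided the action extends to }E_\Gamma.
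\end{equation}
Since $\Phi\Psi(a_i)$ is a word of length at most $|\Psi|$ in the elements $\Phi(a_j)$, we also have
\begin{equation}\label{eq:submult}
\Delta(\phi\psi)\le|\psi|\,\Delta(\phi).
\end{equation}
The group $\free$ has almost fixed points exactly when $\Delta(1)=0$. The goal of this section is the following.

\begin{theorem}[Displacement can always be increased]\label{th:growth}
For each $r\ge3$ there are a finite set $T\subset\Out(\free)$ and $\lambda>1$ with the following property. For every isometric action of $\free$ on a complete CAT(0) space of dimension at most $r-2$, and every $\phi\in\Out(\free)$,
\[\max_{\tau\in T}\Delta(\phi\tau)\ge\lambda\,\Delta(\phi).\]
\end{theorem}

Helly's theorem has been used by Farb \cite{Farb}, Bridson \cite{Bri} and Varghese \cite{Var} to find fixed points for actions of arithmetic groups, mapping class groups and $\Aut(\free)$. Those arguments rely on relations in the acting group. Here only $\free$ acts, and the points that nearly realize $\Delta(\phi)$ for different $\phi$ may be arbitrarily far apart. To compare them we adapt the extremal proof of Lov\'asz's colorful Helly theorem (see \cite{Bar}).

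We first record a local form of the square root growth of displacement found by Breuillard and Fujiwara \cite{BrF}.

\begin{lemma}\label{lem:center}
Let $P$ be a finite set of isometries of a complete CAT(0) space, and let $B_m$ be the ball of radius $m$ in $\langle P\rangle$ for the word metric of $P$. If $d_w(x)\le6$ for all $w\in B_{576}$, then there is a point $x'$ with $d(x,x')\le6$ and $d_a(x')\le\frac12$ for all $a\in P$.
\end{lemma}
\begin{proof}
The function $\max_{w\in B_m}d(wx,\cdot)^2$ is $1$--convex. Let $c_m$ be its minimizer and $q_m$ its minimum. Then $0=q_0\le\dots\le q_{576}\le36$, so $q_{m+1}-q_m\le\frac1{16}$ for some $m<576$.

Let $a\in P\cup\{1\}$. Since $aB_m\subset B_{m+1}$, every point of $B_mx$ lies within $\sqrt{q_{m+1}}$ of $a^{-1}c_{m+1}$. By \eqref{eq:strong}, $d(ac_m,c_{m+1})^2\le q_{m+1}-q_m\le\frac1{16}$. Hence $d(c_m,ac_m)\le\frac12$ for $a\in P$. Finally $d(x,c_m)\le\sqrt{q_m}\le6$, so we may take $x'=c_m$.
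\end{proof}

\begin{proof}[Proof of Theorem \ref{th:growth}]
Let $R=576$. For a nonempty set $I\subset\{1,\dots,r\}$, let $B_I$ be the ball of radius $R$ in $\langle a_i:i\in I\rangle$. Let $T$ consist of the classes of all automorphisms
\[a_i\mapsto a_i\quad(i\in I),\qquad a_j\mapsto a_jw_j\quad(j\notin I),\]
where $I$ is nonempty and each $w_j$ lies in $B_I$. For $0\le n\le r$, define
\[M_n=2R+2+12n,\qquad t=\frac1{(R+1)M_r},\qquad\epsilon_n=\frac14\Big(\frac t4\Big)^n,\]
and put $\lambda=1+\epsilon_r$.

After precomposing the action with an automorphism, we may take $\phi=1$. There is nothing to prove if $\Delta(1)=0$, so rescale the metric to make $\Delta(1)=1$. Suppose, for a contradiction, that
\begin{equation}\label{eq:nogrowth}
\Delta(\tau)<1+\epsilon_r\qquad\text{for all }\tau\in T.
\end{equation}

We begin by finding a smallest set of generators that accounts for nearly all of the displacement. Write $d_I=\max_{i\in I}d_{a_i}$, with $d_\emptyset=0$, and let
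\[Y_n=\{x\in X: d_{a_i}(x)\le M_n\text{ for }1\le i\le r\}.\]
These are nonempty closed convex sets that increase with $n$. Call a set $I$ of size $n$ \define{critical} if $d_I\ge1-\epsilon_n$ throughout $Y_n$. The full set is critical because $\Delta(1)=1$, and the empty set is not critical. Fix a minimal critical set $I$, of size $n\ge1$, and let $J$ be its complement. Put $Y=Y_{n-1}$. For each tuple $\mathbf w=(w_j)_{j\in J}$ of elements of $B_I$, define the closed convex set
\[C(\mathbf w)=\{x\in Y: d_{a_jw_j}(x)\le3\text{ for all }j\in J\}.\]

\begin{claim}\label{cl:corner}
For every $\mathbf w$ and every $i\in I$, there is a point $x_{\mathbf w,i}\in C(\mathbf w)$ at which $d_{I\setminus\{i\}}\le1-3\epsilon_n$.
\end{claim}

By \eqref{eq:nogrowth}, some point $x$ is moved less than $1+\epsilon_r\le2$ by each $a_l$ with $l\in I$ and by each $a_jw_j$ with $j\in J$. Then $d_{a_j}(x)\le2+2R$ for $j\in J$, so $x\in Y_0\subset Y$. As $I\setminus\{i\}$ is not critical, there is also $z\in Y$ with $d_{I\setminus\{i\}}(z)<1-\epsilon_{n-1}$. Let $x_{\mathbf w,i}\in Y$ be the point a fraction $t$ of the way from $x$ to $z$. By convexity,
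\begin{align*}
d_{a_jw_j}(x_{\mathbf w,i})&\le2+t(R+1)M_{n-1}\le3,\\
d_{I\setminus\{i\}}(x_{\mathbf w,i})&\le1+\epsilon_r-t\epsilon_{n-1}=1+\epsilon_r-4\epsilon_n\le1-3\epsilon_n.
\end{align*}
This proves Claim \ref{cl:corner}. In particular each $C(\mathbf w)$ is nonempty.

\begin{claim}\label{cl:color}
There are $j\in J$ and $x\in Y$ such that $d_{a_jw}(x)\le3$ for every $w\in B_I$.
\end{claim}

Fix $p\in X$. Choose $\mu>0$ so small that $\mu\,d(p,x_{\mathbf w,i})^2\le\epsilon_n$ for each of the finitely many points from Claim \ref{cl:corner}. Set
\[F_i=d_{a_i}+\mu\,d(p,\cdot)^2\quad(i\in I),\qquad F=\max_{i\in I}F_i.\]
The function $F$ is $\mu$--convex, so it has a unique minimizer $x(\mathbf w)$ on each $C(\mathbf w)$. Choose $\mathbf w$ to \emph{maximize} $F(x(\mathbf w))$, and call this value $b$. Since $I$ is critical and $Y\subset Y_n$, we have $b\ge1-\epsilon_n$.

For any $c$ with $1-2\epsilon_n\le c<b$, the $r$ closed convex sets
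\[Y\cap\{F_i\le c\}\quad(i\in I),\qquad Y\cap\{d_{a_jw_j}\le3\}\quad(j\in J)\]
have no common point. Because $r\ge\dim X+2$, Lemma \ref{lem:helly} shows that the intersection remains empty when a suitable one of them is omitted. The omitted set cannot be indexed by an $i\in I$, since $x_{\mathbf w,i}$ lies in all the others. Thus $J$ is nonempty and the omitted set is indexed by some $j\in J$.

As $J$ is finite, a single $j$ serves for values of $c$ arbitrarily close to $b$. For this $j$ we have $F\ge b$ on the closed convex set
\[C'=\{x\in Y:d_{a_lw_l}(x)\le3\text{ for all }l\in J\setminus\{j\}\}.\]
Since $x(\mathbf w)\in C'$, it is the unique minimizer of $F$ on $C'$. Now let $\mathbf w'$ be obtained from $\mathbf w$ by replacing $w_j$ with any $w\in B_I$. Then $x(\mathbf w')\in C'$, and $F(x(\mathbf w'))\le b$ by the choice of $\mathbf w$. Uniqueness gives $x(\mathbf w')=x(\mathbf w)$, and hence $d_{a_jw}(x(\mathbf w))\le3$. This proves Claim \ref{cl:color}.

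Take $j$ and $x$ from Claim \ref{cl:color}. Since $1\in B_I$, every $w\in B_I$ satisfies
\[d_w(x)\le d_{a_j}(x)+d_{a_jw}(x)\le6.\]
Lemma \ref{lem:center} gives a point $x'$ with $d(x,x')\le6$ and $d_I(x')\le\frac12$. Displacement functions are $2$--Lipschitz and $x\in Y_{n-1}$, so $x'\in Y_n$. As $\frac12<1-\epsilon_n$, this contradicts the fact that $I$ is critical.
\end{proof}

\begin{remark}[The dimension bound is nearly sharp]
Theorem \ref{th:growth} is false for $X=\R^r$. Let $a_1$ act as translation by $e_1$. For $i\ge2$, let $a_i$ rotate the $(e_1,e_i)$--plane through a small angle $\epsilon$, turning $e_i$ toward $e_1$. Then $\Delta(1)\ge1$.

Given a basis $b_1,\dots,b_r$, choose a homomorphism $\eta\colon\free\to\R$ with $\eta(a_1)=1$ and $|\eta(b_j)|\le1$ for all $j$. This is possible because some $b_j$ has nonzero exponent sum in $a_1$. In coordinates centered at $\epsilon^{-1}(0,\eta(a_2),\dots,\eta(a_r))$, each $g\in\free$ converges to translation by $\eta(g)e_1$ as $\epsilon\to0$. Thus $\limsup_{\epsilon\to0}\Delta(\phi)\le1$ for every $\phi$.
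\end{remark}

\section{Short generators and conformal dimension}\label{sec:conformal}

Conformal dimension is bounded below by exhibiting many disjoint short paths. This length--area method goes back to Pansu and Bourdon (see \cite{MT}), and we use it in the $\ell^p$ form of Bourdon and Pajot \cite{BP}. In $E_\Gamma$ the cosets of $\free$ provide the paths.

\begin{proposition}\label{prop:conformal}
Let $\Gamma\le\Out(\free)$ be free of finite rank, with $E_\Gamma$ hyperbolic. Suppose that a basis of $\Gamma$ contains $k\ge2$ elements $x$ with $|x|\le H$, where $H\ge2$. Then
\[\Cdim(\partial E_\Gamma)\ge1+\frac{\log k}{\log H}.\]
\end{proposition}
\begin{proof}
Lift each basis element $x$ to an automorphism of size $|x|$. The lifts freely generate a subgroup $\tilde\Gamma$, and $E=E_\Gamma=\free\rtimes\tilde\Gamma$. We use the Cayley graph of $E$ on these lifts together with $a_1,\dots,a_r$. Let $\delta$ be its hyperbolicity constant, and base Gromov products at $1$. The retraction $E\to\tilde\Gamma$ shows that $\tilde\Gamma$ is isometrically embedded. Write $a=a_1$.

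We first show that $(\gamma|a\gamma)$ is bounded over $\gamma\in\tilde\Gamma$. Let $\gamma_i$ be the prefix of $\gamma$ of length $i$, where $i\le(\gamma|a\gamma)$. We have $(\gamma_i|\gamma)=i$ and $(a\gamma|a\gamma_i)\ge i-1$. So $(\gamma_i|a\gamma_i)\ge i-1-2\delta$ by \eqref{eq:hyp}, and therefore $d(\gamma_i,a\gamma_i)\le4\delta+3$. If $(\gamma|a\gamma)$ exceeded the size of the ball of radius $4\delta+3$, then $\gamma_i^{-1}a\gamma_i$ would take the same value twice. A nontrivial element of $\tilde\Gamma$ would then commute with $a$, giving a copy of $\Z^2$ in $E$, which is impossible.

Now fix $p>\max\{1,\Cdim(\partial E)\}$. Choose an Ahlfors $Q$--regular metric $\rho$ on $\partial E$, with $Q<p$, that is quasisymmetric to a visual metric of parameter $\alpha$. Each $g\in E$ is uniformly close to a geodesic ray from $1$; let $\xi_g$ be the endpoint of such a ray. We claim that
\begin{equation}\label{eq:lp}
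\sum_{\text{edges }\{g,h\}}\rho(\xi_g,\xi_h)^p<\infty.
\end{equation}
For a suitable constant $\kappa$, the visual ball $U_g$ about $\xi_g$ of radius $\kappa e^{-\alpha d(1,g)}$ contains $\xi_h$ for every neighbor $h$ of $g$. A ray from $1$ to any point of $U_g$ passes uniformly close to $g$. Hence the balls $U_g$ with $d(1,g)=m$ have multiplicity bounded independently of $m$. Let $\rho_g=\sup_{\xi\in U_g}\rho(\xi_g,\xi)$. By quasisymmetry, $U_g$ contains a $\rho$--ball whose radius is a fixed multiple of $\rho_g$. Regularity then bounds $\sum_{d(1,g)=m}\rho_g^Q$ independently of $m$. Since $\partial E$ is uniformly perfect, the quasisymmetry is H\"older \cite[Corollary 11.5]{Hei}, so $\rho_g$ decays exponentially in $d(1,g)$. As $p>Q$, this proves \eqref{eq:lp}.

There is $\epsilon>0$ such that $\rho(\xi_\gamma,\xi_{a\gamma})\ge\epsilon$ for all but finitely many $\gamma\in\tilde\Gamma$. Otherwise, along some sequence, $\gamma$ and $a\gamma$ would converge to the same point of $\partial E$, contrary to the bound on $(\gamma|a\gamma)$.

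The points $\gamma^{-1}$ and $a\gamma^{-1}=\gamma^{-1}\cdot\gamma(a)$ are joined by a path of length $|\gamma(a)|$ inside the coset $\gamma^{-1}\free$. These paths are disjoint for distinct $\gamma\in\tilde\Gamma$. By the triangle inequality and H\"older's inequality, all but finitely many of them contribute at least $\epsilon^p|\gamma(a)|^{1-p}$ to \eqref{eq:lp}. Thus
\[\sum_{\gamma\in\tilde\Gamma}|\gamma(a)|^{1-p}<\infty.\]
There are $k^j$ positive words $\gamma$ of length $j$ in the $k$ given generators, and each has $|\gamma(a)|\le H^j$. So $kH^{1-p}<1$, that is, $p>1+\log k/\log H$. This holds for every $p>\max\{1,\Cdim(\partial E)\}$, and the proposition follows.
\end{proof}

\section{Random generators and linear representations}\label{sec:linear}

Fix $d\ge 1$. For $\rho\colon\free\to\GL_d(\C)$ with character $\chi_\rho$, let
\[\Stab(\rho)=\{\phi\in\Out(\free):\chi_\rho\circ\phi=\chi_\rho\}.\]
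If $\rho$ extends to $E_\Gamma$, then $\Gamma\le\Stab(\rho)$. We will show that a character fixed by many of our random generators is fixed by all twists. That suffices because of the following consequence of a theorem of Formanek and Procesi.

\begin{lemma}\label{lem:FP}
If $\Theta\le\Stab(\rho)$, then $\rho(A)$ is virtually solvable. In particular, $\rho$ is not faithful.
\end{lemma}
\begin{proof}
The theorem of \cite{FP} states that in any finite-dimensional representation of
\[\mathcal H(A)=\langle A\times A,\ t\mid t(w,w)t^{-1}=(1,w)\text{ for }w\in A\rangle,\]
the image of $A\times1$ is virtually solvable. The assignments $(w,1)\mapsto w$, $(1,w)\mapsto\tau_w$ and $t\mapsto a_r$ define a homomorphism $\mathcal H(A)\to\Aut(\free)$, whose image preserves $\chi_\rho$. Therefore $\mathcal H(A)$ acts on the algebra
\[\mathcal A=\C[\free]\big/\{u:\chi_\rho(uv)=0\text{ for all }v\in\C[\free]\}.\]
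A matrix whose positive powers all have trace zero is nilpotent, so $\mathcal A$ is the quotient of $\rho(\C[\free])$ by a nilpotent ideal. The group $\rho(A)$ acts on $\mathcal A$ by conjugation, with virtually solvable image. Elements of the kernel of this action are central in $\mathcal A$, so the commutator subgroup of the kernel is unipotent. Hence $\rho(A)$ is virtually solvable.
\end{proof}

The next proof follows the B\'ezout counting that Kozma and Lubotzky \cite{KL} used for random groups.

\begin{proposition}\label{prop:linear}
Let $D=rd^2$, $L\ge1$ and $k\ge D$. Let $x_i=y_ih_i^{-1}$, for $1\le i\le k$, be random elements of $\Out(\free)$, where all the $y_i$ and $h_i$ are independent and each $h_i$ is uniform in $\Theta_L$. Suppose that $|x_i|\le H$ for every outcome. Then the probability that some faithful $\rho\colon\free\to\GL_d(\C)$ has $x_1,\dots,x_k\in\Stab(\rho)$ is at most
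\[c\,(k+1)^D\,H^{D^2}\Big(1-\frac1{4r}\Big)^{k-D},\]
where $c$ depends only on $r$ and $d$.
\end{proposition}
\begin{proof}
First fix a faithful $\rho$. By Lemma \ref{lem:FP}, some generator $u=\tau_{a_j}$ of $\Theta$ lies outside $\Stab(\rho)$. For any $y$ and $h$, the elements $yh^{-1}$ and $y(uh)^{-1}$ cannot both lie in $\Stab(\rho)$. Letting $h$ range over $\Theta_{L-1}$, we find at least $\frac12\#\Theta_{L-1}\ge\frac1{4r}\#\Theta_L$ elements $h'\in\Theta_L$ with $yh'^{-1}\notin\Stab(\rho)$. Therefore
\begin{equation}\label{eq:escape}
\Pr\big[x_i\in\Stab(\rho)\big]\le1-\frac1{4r}.
\end{equation}

View $V_0=\Hom(\free,\GL_d(\C))$ as an irreducible affine variety of dimension $D$, with the entries of the matrices $\rho(a_i^{\pm1})$ as coordinates. By Noetherianity of $V_0\times V_0$, there is a finite subset of $\free$ such that two characters agreeing on it are equal. So the set $Z_i=\{\rho:x_i\in\Stab(\rho)\}$ is cut out of $V_0$ by polynomials of degree at most $c_1H$, where $c_1=c_1(r,d)\ge1$.

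Suppose a faithful $\rho$ lies in every $Z_i$. Starting from $V_0$, repeat the following step as long as possible: choose $i_{q+1}$ with $V_q\not\subset Z_{i_{q+1}}$, and let $V_{q+1}$ be an irreducible component of $V_q\cap Z_{i_{q+1}}$ containing $\rho$. The dimension drops each time. So we stop at some $q\le D$ with a variety $V_q$ that contains a faithful representation and lies in every $Z_i$.

There are at most $(k+1)^D$ possible index sequences $(i_1,\dots,i_q)$. Fix one, and condition on $x_{i_1},\dots,x_{i_q}$. By B\'ezout's inequality \cite[Proposition 2.3]{HS}, for any irreducible $V\subset V_0$ the degrees of the components of $V\cap Z_i$ sum to at most $\deg(V)(c_1H)^{D}$. Thus at most $\deg(V_0)(c_1H)^{D^2}$ varieties can occur as $V_q$. In each of those that contains a faithful representation, select one. The remaining $x_i$ are independent of these selections. By \eqref{eq:escape}, the probability that they all fix the character of a given selected representation is at most $(1-\frac1{4r})^{k-D}$. A union bound completes the proof.
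\end{proof}

\section{Extensions with no small model}\label{sec:finish}

A single application of Proposition \ref{prop:random} now gives a group with all three properties.

\begin{remain}[No hyperbolization in bounded dimension]
For every $r\ge3$ and $d\ge1$ there is a free, purely atoroidal, convex cocompact subgroup $\Gamma\le\Out(\free)$ whose hyperbolic extension $E_\Gamma$ has the following properties.
\begin{enumerate}
\item In every isometric action of $E_\Gamma$ on a complete CAT(0) space of dimension at most $r-2$, the fiber $\free$ has almost fixed points.
\item The conformal dimension of $\partial E_\Gamma$ is greater than $d$.
\item No representation $E_\Gamma\to\GL_d(\C)$ is faithful.
\end{enumerate}
\end{remain}
\begin{proof}
Take $T$ and $\lambda$ from Theorem \ref{th:growth}. For $m\ge1$, let $T^m$ be the set of products of $m$ elements of $T$, and let
\[S=T^m\cup\Theta_m.\]
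Then $\log\#S$ is at most a constant multiple of $m$. Applying Proposition \ref{prop:random} to the elements of $S$ gives random elements $x_s=s\theta_s$, for $s\in S$, such that
\begin{equation}\label{eq:cost}
\|\theta_s\|\le C_1m^2\quad(s\in S),\qquad\qquad\|x_s\|\le H_m=2C_1m^3\quad(s\in\Theta_m).
\end{equation}
Here $C_1\ge1$ depends only on $r$. Let $k_m=\#\Theta_m\ge3^m$. Choose $m$ so large that $k_m\ge rd^2$, that
\begin{equation}\label{eq:choice}
\lambda^m>C_1m^2\qquad\text{and}\qquad\frac{\log k_m}{\log H_m}>d,
\end{equation}
and that the bound in Proposition \ref{prop:linear}, with $k=k_m$ and $H=H_m$, is less than $\frac12$.

By Propositions \ref{prop:random} and \ref{prop:linear}, there is an outcome with two properties: the $x_s$ freely generate a purely atoroidal, convex cocompact subgroup $\Gamma$, and $\Gamma$ fixes the character of no faithful representation $\free\to\GL_d(\C)$. The second property gives (3). The group $E_\Gamma$ is hyperbolic by Theorem \ref{th:DT}, and (2) follows from Proposition \ref{prop:conformal} and \eqref{eq:choice}.

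To prove (1), let $E_\Gamma$ act on a complete CAT(0) space of dimension at most $r-2$. Applying Theorem \ref{th:growth} $m$ times produces $s\in T^m$ with $\Delta(s)\ge\lambda^m\Delta(1)$. Since $x_s\in\Gamma$, relations \eqref{eq:invariant}, \eqref{eq:submult} and \eqref{eq:cost} give
\[\lambda^m\Delta(1)\le\Delta(s)=\Delta(x_s\theta_s^{-1})=\Delta(\theta_s^{-1})\le C_1m^2\,\Delta(1).\]
By \eqref{eq:choice}, this forces $\Delta(1)=0$.
\end{proof}

\begin{remark}\label{rem:exponent}
The positive words of length $j$ in the generators $x_s$, for $s\in\Theta_m$, give at least $3^{mj}$ elements of $\Gamma$ that move $\rose$ by at most $2j\log H_m$ in the metric $\dsym$. So the exponential growth rate of the contracting orbit $\Gamma\cdot\rose$ is at least $m\log3/(2\log H_m)$, which tends to infinity with $m$.
\end{remark}

\begin{recor}
Let $E_\Gamma$ be as in Theorem \ref{th:main}.
\begin{enumerate}
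\item $E_\Gamma$ has geometric dimension $2$ and CAT(0) dimension at least $r-1$.
\item If $E_\Gamma$ acts by cellular isometries on a piecewise Euclidean or piecewise hyperbolic CAT(0) complex with finitely many shapes of cells and dimension at most $r-2$, then $\free$ fixes a point.
\end{enumerate}
Moreover, for each fixed $r\ge3$ the hyperbolic groups $F_r\rtimes F_k$ fall into infinitely many quasi-isometry classes, and hyperbolic groups of the form $F_n\rtimes F_2$ have arbitrarily large CAT(0) dimension.
\end{recor}
\begin{proof}
Gluing the mapping tori of a basis of $\Gamma$ along a common rose gives an aspherical $2$--complex with fundamental group $E_\Gamma$. The group is not free, since it has a nontrivial finitely generated normal subgroup of infinite index. In a proper semisimple action the infinite order element $a_1$ has positive translation length, so $\free$ cannot have almost fixed points. This proves (1).

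In (2) the complex is complete \cite[Chapter I.7]{BH}. Pass to the barycentric subdivision, in which distinct vertices of one orbit have disjoint open stars. As there are finitely many shapes, there is $\epsilon>0$ such that every $\epsilon$--ball lies in the open star of a vertex. Choose a point $x$ that each $a_i$ moves less than $\epsilon$, and a vertex $v$ whose open star contains the $\epsilon$--ball about $x$. Then $a_ix$ lies in the open stars of both $v$ and $a_iv$. Hence $a_iv=v$ for all $i$.

The statement about quasi-isometry classes follows from Theorem \ref{th:main}(2). For the last statement, write $E_\Gamma=\free\rtimes\tilde\Gamma$ for the group constructed above, so that $\tilde\Gamma$ is free of some rank $k\ge2$. The retract $\tilde\Gamma$ is quasiconvex. It is also malnormal. Indeed, suppose $g\gamma g^{-1}=\gamma'$ with $1\ne g\in\free$ and $\gamma,\gamma'\in\tilde\Gamma$. Projecting to $\Gamma$ gives $\gamma=\gamma'$, and then $\gamma=1$ because $E_\Gamma$ contains no $\Z^2$.

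Identify $\tilde\Gamma$ with a subgroup of index $k-1$ in $F_2$, and form
\[G=E_\Gamma*_{\tilde\Gamma}F_2.\]
An amalgam of hyperbolic groups over a subgroup that is quasiconvex in both and malnormal in one is hyperbolic \cite{BF,KM}, so $G$ is hyperbolic. By Bass--Serre theory, the kernel of the retraction $G\to F_2$ that kills $\free$ is a free product of $k-1$ copies of $\free$. Thus $G\cong F_{r(k-1)}\rtimes F_2$. Since $G$ contains $E_\Gamma$, its CAT(0) dimension is at least $r-1$.
\end{proof}

\end{document}
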